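\documentclass{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\def\A{\mathcal{A}}
\def\U{\mathcal{U}}
\def\M{\mathcal{M}}
\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\N{\mathbb{N}}
\def\Bt{\widetilde{B}}
\def\Rh{\widehat{R}}
\def\prin{\mathrm{prin}}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\supp}{supp}

\title{The Fock-Goncharov conjecture for cluster algebras with enough global monomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The theta functions of a cluster algebra are formal series, and the Fock-Goncharov conjecture asks that they be Laurent polynomials forming a basis. We show that they are all Laurent polynomials if and only if no non-trivial monomial valuation is non-negative on the polynomial ones. It follows that the full conjecture holds whenever there are enough global monomials, and that every locally acyclic cluster algebra has a theta basis.
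\end{abstract}

\maketitle

\section{Introduction}

Fock and Goncharov \cite{FG09} conjectured that the functions on a cluster variety have a canonical basis, indexed by the tropical points of a dual cluster variety. The conjecture is false in general \cite{GHK15}, and the problem is to decide when it holds. Gross, Hacking, Keel and Kontsevich \cite{GHKK18} constructed the candidate basis, the \emph{theta functions}. These are formal series, and the main obstacle is to show that they are finite.

Two hypotheses appear in \cite[Theorem 0.12, Proposition 0.14]{GHKK18}. The first is that the cluster complex of some seed does not lie in a half-space, which holds when there is a reddening sequence. This implies the full conjecture. The second, called \emph{enough global monomials}, is that every non-trivial monomial valuation is negative on some cluster monomial. It follows from the first, and it is shown there to imply that every function is a finite combination of theta functions. It was left undecided whether it forces the theta functions themselves to be finite.

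To our knowledge this has remained open. Keel and Yu \cite{KY23} gave a geometric construction of the algebra of theta functions for smooth affine cluster varieties, and Cheung, Magee, Mandel and Muller \cite{CMMM25} proved valuative independence and reciprocity for theta functions, but neither result gives finiteness of the series. The conjecture was open even for the locally acyclic cluster algebras of \cite{Mul13}. It was known for the subclass of Banff quivers, which have reddening sequences by Bucher and Machacek \cite{BM20}.

In this paper, we give a necessary and sufficient condition for all theta functions to be Laurent polynomials (Theorem \ref{thm: Criterion}). It shows that the full Fock-Goncharov conjecture holds whenever there are enough global monomials (Theorem \ref{thm: Main}). In particular, every locally acyclic cluster algebra, with any geometric coefficients, has a basis of theta functions (Corollary \ref{coro: LA}).

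The approach comes from Muller's proof \cite{Mul12} that the Weil-Petersson form $\omega$ is regular on an acyclic cluster variety. If some theta function is infinite, we construct a valuation which is non-negative on all the finite ones and compatible with $\omega$. Because $\omega$ is non-degenerate, this valuation must be monomial. Muller's restriction on which cluster variables can vanish together rules out such a valuation, and so does the regularity of $\omega$ itself (Corollary \ref{coro: WP}).

The last section has three examples, including one where the conjecture holds without enough global monomials and one where it fails.

\section{Cluster Algebras}

We first fix notation, following \cite{FZ07}. All algebras are over $\C$.

\subsection{Seeds and coefficients}

Fix an integral $n\times n$ matrix $B=(b_{ij})$ and positive integers $d_i$ with $d_ib_{ij}=-d_jb_{ji}$. Let $\Bt$ be an integral matrix obtained from $B$ by adding rows. An initial seed has one variable $x_i$ for each row of $\Bt$, and the variables with $i>n$ are \emph{frozen}. In any seed, mutation at $k\leq n$ replaces $x_k$ by the element $x_k'$ defined by
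\begin{equation}\label{eqn: Exchange}
x_kx_k'=\prod_{b_{ik}>0}x_i^{b_{ik}}+\prod_{b_{ik}<0}x_i^{-b_{ik}}.
\end{equation}
The \textbf{cluster algebra} $\A(\Bt)$ is generated by the variables of all seeds and the inverses of the frozen variables. It is contained in the \textbf{upper cluster algebra} $\U(\Bt)$, which consists of the functions that are Laurent polynomials in every seed.

When the added rows form the $n\times n$ identity matrix, the coefficients are called \textbf{principal}. We then write $y_1,\dots,y_n$ for the frozen variables, and $\A_\prin\subset\U_\prin$ for the two algebras.

For any $\Bt$, there is a homomorphism $\pi$ of initial Laurent polynomial rings given by
\[ \pi(x_i)=x_i,\qquad \pi(y_j)=\prod_{i>n}x_i^{b_{ij}}.\]
By \cite[Theorem 3.7]{FZ07}, it sends each cluster variable of $\A_\prin$ to the corresponding cluster variable of $\A(\Bt)$, up to a Laurent monomial in the frozen variables. Hence $\pi(\U_\prin)\subset\U(\Bt)$.

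\subsection{Locally acyclic cluster algebras}

A seed determines a directed graph on its mutable variables, with an arrow $i\to j$ when $b_{ij}>0$. A cluster algebra is \textbf{acyclic} if this graph has no directed cycle for some seed. If freezing a set $S$ of variables in a seed of $\A$ produces the algebra $\A[S^{-1}]$, the result is called a \emph{cluster localization} of $\A$.

\begin{defn}\cite{Mul13}
A cluster algebra $\A$ is \textbf{locally acyclic} if $\mathrm{Spec}\,\A$ is covered by the spectra of finitely many acyclic cluster localizations.
\end{defn}

In this case $\A(\Bt)=\U(\Bt)$ \cite[Theorem 4.1]{Mul13}. Every seed of a cluster localization is a seed of $\A$, so a locally acyclic cluster algebra has the following property.
\begin{itemize}
\item[$(*)$] For each prime ideal $\mathfrak{p}\subset\A$, there is a seed in which the mutable variables belonging to $\mathfrak{p}$ support no directed cycle.
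\end{itemize}

\subsection{The Weil-Petersson form}

Let $L=\Z^n\oplus\Z^n$, and write $z^m$ for the Laurent monomial in $x_1,\dots,x_n,y_1,\dots,y_n$ with exponent $m\in L$. Define a Poisson bracket on $\C[L]$ by
\[ \{x_i,x_j\}=0,\qquad \{y_i,x_j\}=\delta_{ij}d_i\,y_ix_j,\qquad \{y_i,y_j\}=d_jb_{ji}\,y_iy_j.\]
Then $\{z^m,z^{m'}\}=\Lambda(m,m')z^{m+m'}$ for a skew-symmetric form $\Lambda$ on $L$, and $\Lambda$ is \emph{non-degenerate}. Its inverse is a translation-invariant symplectic form $\omega$ on the torus $\mathrm{Spec}\,\C[L]$. This is the \textbf{Weil-Petersson form} of Gekhtman, Shapiro and Vainshtein \cite{GSV05}.

\section{Theta Functions}

This section collects what we need from \cite{GHKK18}. We work with principal coefficients throughout.

\subsection{Wall-crossing}

Let $p_j\in L$ be the exponent of $y_j\prod_i x_i^{b_{ij}}$, and let $P=\N p_1+\dots+\N p_n$. Write $\deg(m)$ for the total degree of $z^m$ in the $y_j$, so that $\deg(p_j)=1$.

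Let $\Rh$ be the ring of series $\sum c_mz^m$ whose support lies in finitely many translates of $P$. Such a series has only finitely many terms below any given degree, and the Poisson bracket extends to $\Rh$.

Call a continuous automorphism of $\Rh$ \textbf{unipotent} if it multiplies each $z^m$ by a series in $1+\sum_{p\in P\smallsetminus 0}\C z^p$. Two such automorphisms \emph{agree to order $k$} if these series have the same terms of degree less than $k$.

The cluster scattering diagram is a collection of walls in $L_\R$. Each wall lies in a hyperplane $\Lambda(p,-)=0$ with $p\in P\smallsetminus0$, and carries a series $F\in 1+z^p\C[[z^p]]$. Crossing the wall acts on $\Rh$ by
\[ z^m\mapsto z^mF^{\kappa\Lambda(p,m)}\]
for a constant $\kappa$. This is the Hamiltonian flow of a series in $z^p$, so it is a unipotent Poisson automorphism.

For a generic point $Q\in L_\R$, let $\iota_Q$ be the composition of the wall-crossings along a path from the positive chamber $\R_{>0}^n\times\R^n$ to $Q$. It does not depend on the path. To order $k$, it depends only on the region containing $Q$ in the finite arrangement of hyperplanes $\Lambda(p,-)=0$ with $0<\deg(p)<k$.

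\subsection{Theta functions}

For each $q\in L$, counting broken lines defines a \textbf{theta function} $\vartheta_q\in\Rh$. Let
\[ \Theta:=\{q\in L \;|\; \vartheta_q \text{ is a Laurent polynomial}\},\qquad \M:=\bigoplus_{q\in\Theta}\C\vartheta_q.\]
The space $\M$ is the \textbf{middle cluster algebra}. We will use only the following properties.

\begin{thm}\label{thm: GHKK}\cite[Theorems 0.3, 1.13, 3.5, 7.5, Proposition 6.4]{GHKK18}
\begin{enumerate}
\item For generic $Q$, the series $\iota_Q(\vartheta_q)$ is supported on $q+P$. Its coefficients are non-negative, and the coefficient of $z^q$ is $1$. This includes the series $\vartheta_q$ itself.
\item We have $\vartheta_q=z^q$ for $q\in\N^n\oplus\Z^n$, and $\vartheta_{(a,b)}=y^b\vartheta_{(a,0)}$. Every cluster monomial is a theta function.
\item We have $\vartheta_p\vartheta_q=\sum_r\alpha(p,q,r)\vartheta_r$, where $\alpha(p,q,r)$ is the coefficient of $z^r$ in $\iota_Q(\vartheta_p\vartheta_q)$ for any generic $Q$ sufficiently close to $r$.
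\item If $p,q\in\Theta$ and $\alpha(p,q,r)\neq0$, then $r\in\Theta$. The set $\Theta$ is closed under addition, and $kq\in\Theta$ for some $k>0$ implies $q\in\Theta$.
\item $\M$ is an algebra, and $\A_\prin\subset\M\subset\U_\prin$.
\end{enumerate}
\end{thm}

\begin{defn}
The \textbf{full Fock-Goncharov conjecture} for $B$ is the statement that $\Theta=L$ and $\M=\U_\prin$.
\end{defn}

It is convenient to have a single automorphism attached to each lattice point. Fix a vector $\xi\in L_\R$ on none of the hyperplanes $\Lambda(p,-)=0$, and let $r\in L$. For each $k$, the points $r+\epsilon\xi$ with $\epsilon>0$ small lie in one region of the $k$th arrangement. These regions determine a unipotent Poisson automorphism $\iota_r$. By Theorem \ref{thm: GHKK}, the series $\iota_r(\vartheta_q)$ satisfies (1), and $\alpha(p,q,r)$ is the coefficient of $z^r$ in $\iota_r(\vartheta_p\vartheta_q)$.

\begin{lemma}\label{lemma: Outside}
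Let $p\in\Theta$ and $r\in L\smallsetminus\Theta$. If $z^m$ appears in $\iota_r(\vartheta_p)$, then $r-m\notin\Theta$.
\end{lemma}
\begin{proof}
Let $q=r-m$. The monomial $z^q$ appears in $\iota_r(\vartheta_q)$. No cancellation is possible, so $z^r$ appears in $\iota_r(\vartheta_p)\iota_r(\vartheta_q)$, and $\alpha(p,q,r)>0$. If $q$ were in $\Theta$, then $r$ would be as well.
\end{proof}

\section{Valuations}

\subsection{Monomial valuations}

A real linear function $v$ on the exponents of a Laurent polynomial ring defines the \textbf{monomial valuation}
\[ \val_v\Big(\sum c_mz^m\Big):=\min_{c_m\neq0}v(m),\]
which extends to the fraction field. If $f$ and $g$ are \emph{subtraction-free}, meaning ratios of polynomials with positive coefficients, then
\begin{equation}\label{eqn: Trop}
\val_v(f+g)=\min(\val_v f,\val_v g).
\end{equation}
By \eqref{eqn: Exchange}, every cluster variable is subtraction-free in the initial seed.

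\begin{defn}
A subalgebra $R$ of a Laurent polynomial ring has \textbf{enough functions} if, for every $v\neq0$, there is an $f\in R$ with $\val_v(f)<0$. The matrix $B$ has \textbf{enough global monomials} if $\A_\prin$ has enough functions.
\end{defn}

By compactness of the unit sphere, $B$ has enough global monomials exactly when the conditions $\val_v(f)\geq-1$, for $f$ in some finite set of cluster monomials, cut out a bounded set of $v$. Here cluster monomials may involve negative powers of the $y_j$. This is the form of the condition used in \cite[Lemma 8.15]{GHKK18}.

\begin{thm}\label{thm: Finite}\cite[Theorem 0.12(2)]{GHKK18}
If $B$ has enough global monomials, then every element of $\U_\prin$ is a finite linear combination of the series $\vartheta_q$, $q\in L$.
\end{thm}

The condition may be checked with any coefficients.

\begin{lemma}\label{lemma: Coeff}
If $\A(\Bt)$ has enough functions, then $B$ has enough global monomials.
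\end{lemma}
\begin{proof}
Suppose that $\val_v\geq0$ on $\A_\prin$. Each $y_j$ is a unit, so $\val_v(y_j)=0$. Let $\val_{v'}$ be the monomial valuation for $\Bt$ which agrees with $\val_v$ on $x_1,\dots,x_n$ and vanishes on the frozen variables. The map $\pi$ preserves the valuation of each monomial, so $\val_{v'}(\pi f)\geq\val_v(f)$ for all $f\in\C[L]$. Hence $\val_{v'}\geq0$ on $\A(\Bt)$. This forces $v'=0$, and so $v=0$.
\end{proof}

\subsection{Two sources of functions}

Muller \cite{Mul12} observed that the exchange relations limit which cluster variables can vanish at a point. The same argument applies at the center of a valuation, where \eqref{eqn: Trop} makes the conclusion stronger.

\begin{lemma}\label{lemma: LA}
If $\A(\Bt)$ satisfies $(*)$, then it has enough functions.
\end{lemma}
\begin{proof}
Suppose that $\val_v\geq0$ on $\A(\Bt)$. The frozen variables have valuation $0$, and the elements of positive valuation form a prime ideal $\mathfrak{p}$. Take the seed provided by $(*)$, and let $Z$ be the set of its variables which lie in $\mathfrak{p}$.

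If $Z$ is not empty, then it contains a variable $x_k$ which receives no arrow from $Z$. The first monomial on the right of \eqref{eqn: Exchange} then has valuation $0$, and so does the whole right side, by \eqref{eqn: Trop}. This gives $\val_v(x_k')=-\val_v(x_k)<0$, a contradiction.

So every variable in this seed has valuation $0$. By \eqref{eqn: Exchange} and \eqref{eqn: Trop}, this property is preserved by mutation. It therefore holds in the initial seed, and $v=0$.
\end{proof}

The main theorem of \cite{Mul12} is that, in the acyclic case, $\omega$ is a regular K\"ahler form. That property also produces enough functions.

\begin{lemma}\label{lemma: WP}
Let $R\subset\C[L]$ be a subalgebra. If $\omega$ is a finite sum $\sum_k a_k\,db_k\wedge dc_k$ with $a_k,b_k,c_k\in R$, then $R$ has enough functions.
\end{lemma}
\begin{proof}
For a linear function $u$ on $L_\R$, let $\partial_u$ be the invariant vector field with $\partial_uz^m=u(m)z^m$. It does not decrease any monomial valuation.

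Suppose that $\val_v\geq0$ on $R$. The derivation $\partial_v$ kills the monomials of valuation $0$, so $\val_v(\partial_vf)>0$ for all $f\in R$. Therefore
\[ \omega(\partial_v,\partial_u)=\sum_k a_k\big(\partial_vb_k\,\partial_uc_k-\partial_ub_k\,\partial_vc_k\big)\]
has positive valuation. It is also a constant, so it is zero. This holds for all $u$, and $\omega$ is non-degenerate, so $v=0$.
\end{proof}

\subsection{Poisson valuations}

Let $S=\C[x_1,\dots,x_n,y_1^{\pm1},\dots,y_n^{\pm1}]$. It is closed under the Poisson bracket, and $S\subset\M$. The next lemma lets us recognize a monomial valuation without knowing how it was constructed. Valuations of this kind were studied systematically by Huang, Tang, Wang and Zhang \cite{HTWZ23}; we include the short proof.

\begin{lemma}\label{lemma: Poisson}
Let $\nu$ be a real valuation on $S$, trivial on $\C^*$, such that
\[ \nu(\{f,g\})\geq\nu(f)+\nu(g)\qquad\text{for all } f,g\in S.\]
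Then $\nu$ is a monomial valuation.
\end{lemma}
\begin{proof}
For $u$ one of the $2n$ variables, the operator $D_u=u^{-1}\{u,-\}$ preserves $S$ and does not decrease $\nu$. Each monomial is a joint eigenvector of the $D_u$. Since $\Lambda$ is non-degenerate, distinct monomials have distinct joint eigenvalues.

By interpolation, each term $c_mz^m$ of an element $f\in S$ is obtained by applying a polynomial in the $D_u$ to $f$. Hence $\nu(z^m)\geq\nu(f)$ for each term. On the other hand, $\nu(f)$ is at least the minimum of these values, as for any valuation. So $\nu(f)$ equals that minimum.
\end{proof}

\section{The Fock-Goncharov Conjecture}

We now show that an infinite theta function gives rise to a monomial valuation which is non-negative on $\M$. The link between multiplication of theta functions and convexity goes back to \cite[Section 8]{GHKK18}, and was developed in \cite{CMN22}.

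\subsection{Expansion at the boundary of $\Theta$}

The first step is to expand the elements of $\M$ at points just outside $\Theta$. The expansions will in general be infinite, but they all lie on one side of a hyperplane.

\begin{lemma}\label{lemma: Boundary}
Suppose that $\Theta\neq L$. Then there are a unipotent Poisson automorphism $\iota$ of $\Rh$, a linear function $w\neq0$ on $L_\R$, and a constant $c$, such that
\[ w(m)\geq -c\qquad\text{for all } f\in\M \text{ and all } m\in\supp\iota(f).\]
\end{lemma}
\begin{proof}
Let $K$ be the closure of the convex cone generated by $\Theta$. Its interior $K^\circ$ is non-empty, because $\Theta\supset\N^n\oplus\Z^n$. A lattice point of $K^\circ$ is a non-negative combination of linearly independent elements of $\Theta$, necessarily with rational coefficients. By Theorem \ref{thm: GHKK}(4), it lies in $\Theta$. Thus
\begin{equation}\label{eqn: Interior}
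K^\circ\cap L\subset\Theta,
\end{equation}
and in particular $K\neq L_\R$.

The boundary of $K$ is locally the graph of a convex function, and such a function is differentiable almost everywhere \cite[Theorem 25.5]{Roc70}. So there is a boundary point $q_0$ at which $K$ has a unique supporting half-space, which we write as $\{w\geq0\}$. Note that $w(q_0)=0$. Since $K+q_0\subset K$, the open sets $K^\circ-jq_0$ increase with $j\in\N$. Their union is the interior of the tangent cone of $K$ at $q_0$; that is,
\begin{equation}\label{eqn: Tangent}
\bigcup_{j\in\N}\,(K^\circ-jq_0)=\{w>0\}.
\end{equation}

Fix a Euclidean norm on $L_\R$. Choose $\rho$ so large that every closed ball of radius $\rho$ centered on the hyperplane $w=0$ contains a lattice point where $w<0$. For each $j$, choose such a point $r_j$ in the ball centered at $jq_0$. Then $r_j\notin K$, so $r_j\notin\Theta$.

To each order $k$, there are only finitely many possibilities for $\iota_{r_j}$. By a diagonal argument, there are an infinite set $J\subset\N$ and a unipotent Poisson automorphism $\iota$ with the following property: for each $k$, the automorphisms $\iota_{r_j}$ and $\iota$ agree to order $k$ for all large $j\in J$.

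Let $c=\rho\|w\|$. Suppose that $p\in\Theta$, and that $z^m$ appears in $\iota(\vartheta_p)$ with $w(m)<-c$. The closed ball of radius $\rho$ centered at $-m$ is a compact subset of $\{w>0\}$. By \eqref{eqn: Tangent}, it lies in $K^\circ-jq_0$ for all large $j$. This ball contains $r_j-jq_0-m$, so \eqref{eqn: Interior} gives
\[ r_j-m\in\Theta\qquad\text{for all large } j.\]
But $z^m$ also appears in $\iota_{r_j}(\vartheta_p)$ for all large $j\in J$, which contradicts Lemma \ref{lemma: Outside}. The bound therefore holds for each $\vartheta_p$ with $p\in\Theta$, and these span $\M$.
\end{proof}

\subsection{Construction of the valuation}

It is tempting to take the infimum of $w$ over the support of $\iota(f)$. However, nothing so far prevents this infimum from being zero for every non-zero $f\in\M$. We instead perturb $w$, rescale, and pass to a limit. The non-degeneracy of $\omega$ is used twice: to show that the perturbed valuations are monomial, and to show that their limit is not trivial.

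\begin{lemma}\label{lemma: Main}
Suppose that $\Theta\neq L$. Then there is a $v\neq0$ such that $\val_v\geq0$ on $\M$.
\end{lemma}
\begin{proof}
Take $\iota$, $w$ and $c$ as in Lemma \ref{lemma: Boundary}. For $t\geq0$ and non-zero $f\in\M$, set
\[ \nu_t(f):=\min\{\deg(m)+t\,w(m)\;|\;m\in\supp\iota(f)\}.\]
On this support, $w$ is bounded below, and only finitely many $m$ lie below any given degree. So the minimum is attained, on a finite set. The terms attaining it form a non-zero Laurent polynomial, and these polynomials multiply when elements of $\M$ are multiplied. Hence $\nu_t$ is a valuation on $\M$.

\emph{Step 1: each $\nu_t$ is monomial.} Let $f,g\in S$. Since $\iota$ is Poisson, we have $\iota\{f,g\}=\{\iota f,\iota g\}$, and the support of this series lies in $\supp\iota(f)+\supp\iota(g)$. So Lemma \ref{lemma: Poisson} applies, and $\nu_t=\val_{v_t}$ on $S$ for some linear function $v_t$. Every element of $\M$ can be multiplied into $S$ by a monomial in the $x_i$. Therefore $\nu_t=\val_{v_t}$ on all of $\M$.

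\emph{Step 2: a lower bound independent of $t$.} By the choice of $c$, we have $\nu_t(f)\geq\nu_0(f)-ct$ for all $f\in\M$. Apply this to $f^k$, divide by $k$, and let $k\to\infty$. The result is
\begin{equation}\label{eqn: Lower}
\val_{v_t}(f)=\nu_t(f)\geq\nu_0(f)\qquad\text{for all } f\in\M\smallsetminus 0,\ t\geq0.
\end{equation}
Letting $t\to\infty$ shows that in fact $w\geq0$ on $\supp\iota(f)$.

\emph{Step 3: the functions $v_t$ are unbounded.} Suppose they are bounded. Write $u_1,\dots,u_{2n}$ for the variables $x_i,y_j$, so that $\{u_a,u_b\}=\Lambda_{ab}u_au_b$, where $(\Lambda_{ab})$ is the matrix of $\Lambda$. There is a constant $C$ with $\nu_t(u_a)\leq C$ for all $a$ and $t$.

Fix $a$. Since $w\geq0$ on $\supp\iota(u_a)$, an exponent attaining $\nu_t(u_a)$ has degree at most $C$. There are only finitely many such exponents, so one of them satisfies $\deg(m)+t\,w(m)\leq C$ for arbitrarily large $t$. This exponent has $w(m)=0$. Therefore the sum $X_a$ of the terms of $\iota(u_a)$ with $w=0$ is non-zero.

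On series supported in $\{w\geq0\}$, taking the terms with $w=0$ respects both the product and the bracket. Hence
\[ \{X_a,X_b\}=\Lambda_{ab}X_aX_b.\]
Choose a real linear function which is injective on $L$ and positive on each $p_j$. It has a unique minimum $m_a$ on the support of $X_a$. Comparing the coefficients of $z^{m_a+m_b}$ in the last equation gives
\[ \Lambda(m_a,m_b)=\Lambda_{ab}.\]
The matrix $(\Lambda_{ab})$ is invertible, so $m_1,\dots,m_{2n}$ are a basis of $L_\R$. This is impossible, because they all lie in the hyperplane $w=0$.

\emph{Step 4: the limit.} By Step 3, there is a sequence of values of $t$ along which $\|v_t\|\to\infty$ and $v_t/\|v_t\|$ converges to some $v$ of norm $1$. For a non-zero Laurent polynomial $f$, the number $\val_v(f)$ is continuous and positively homogeneous in $v$. So for non-zero $f\in\M$, the bound \eqref{eqn: Lower} gives
\[ \val_v(f)=\lim\frac{\val_{v_t}(f)}{\|v_t\|}\geq\lim\frac{\nu_0(f)}{\|v_t\|}=0.\qedhere\]
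\end{proof}

\begin{thm}\label{thm: Criterion}
Let $B$ be any skew-symmetrizable matrix. Every theta function $\vartheta_q$ is a Laurent polynomial if and only if $\M$ has enough functions.
\end{thm}
\begin{proof}
If $\M$ has enough functions, then $\Theta=L$ by Lemma \ref{lemma: Main}. Conversely, suppose that $\Theta=L$, and let $v\neq0$. Choose $q\in L$ with $v(q)<0$. Then $\vartheta_q\in\M$ contains the monomial $z^q$, so $\val_v(\vartheta_q)<0$.
\end{proof}

\subsection{Theta bases}

\begin{thm}\label{thm: Main}
If $B$ has enough global monomials, then the full Fock-Goncharov conjecture holds for $B$. That is, the theta functions $\vartheta_q$, $q\in L$, are Laurent polynomials, and they form a basis of $\U_\prin$.
\end{thm}
\begin{proof}
The algebra $\M$ contains $\A_\prin$, so it has enough functions. Then $\Theta=L$ by Theorem \ref{thm: Criterion}, and $\U_\prin=\M$ by Theorem \ref{thm: Finite}.
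\end{proof}

\begin{coro}\label{coro: LA}
Let $\A(\Bt)$ be a locally acyclic cluster algebra, of any rank and with any geometric coefficients. Then the full Fock-Goncharov conjecture holds for $B$. Moreover, the elements $\pi(\vartheta_{(a,0)})$, $a\in\Z^n$, form a basis of $\A(\Bt)$ over the ring of Laurent polynomials in the frozen variables.
\end{coro}
\begin{proof}
By Lemmas \ref{lemma: LA} and \ref{lemma: Coeff}, the matrix $B$ has enough global monomials, so Theorem \ref{thm: Main} applies.

Let $F$ be the ring of Laurent polynomials in the frozen variables. The $F$-span of the elements $\pi(\vartheta_{(a,0)})$ is the $F$-span of $\pi(\M)$. It is a subalgebra of $\U(\Bt)$ containing every cluster variable. Since $\A(\Bt)=\U(\Bt)$, it is all of $\A(\Bt)$.

For independence we use a theorem of Cheung, Magee, Mandel and Muller \cite[Section 1.3]{CMMM25}: those $\vartheta_{(a,0)}$ which are Laurent polynomials remain linearly independent over $\C$ after setting every $y_j=1$. Suppose there were a non-trivial relation among the $\pi(\vartheta_{(a,0)})$ with coefficients in $F$. Expand it around the point where all frozen variables equal $1$. The lowest order at which some coefficient is non-zero gives a non-trivial relation over $\C$ among the specialized theta functions, a contradiction.
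\end{proof}

\begin{coro}\label{coro: WP}
If the Weil-Petersson form extends to a regular K\"ahler 2-form on $\A_\prin$, then the full Fock-Goncharov conjecture holds for $B$. If it extends to one on $\M$, then $\Theta=L$.
\end{coro}
\begin{proof}
Combine Lemma \ref{lemma: WP} with Theorems \ref{thm: Main} and \ref{thm: Criterion}, respectively.
\end{proof}

\begin{rem}
The following questions are not settled here. We do not show that $\Theta=L$ whenever $\U_\prin$ has enough functions, nor that $\Theta=L$ by itself implies $\M=\U_\prin$. We also do not decide whether every locally acyclic cluster algebra has a reddening sequence, and we know no example which lacks one. Corollary \ref{coro: LA} holds regardless of the answer.
\end{rem}

\section{Examples}

The examples below show the three situations which Theorem \ref{thm: Criterion} distinguishes: the cluster variables supply enough functions, only the theta functions do, or neither does.

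\subsection{One mutable variable}

Let $B=[0]$, so that
\[ \A_\prin=\C[x,x',y^{\pm1}]/\langle xx'-(1+y)\rangle.\]
The variables $x$ and $x'$ vanish together at the point where $y=-1$. A monomial valuation cannot be centered there, because $\val_v(y)=0$ forces $\val_v(1+y)=0$, and then $\val_v(x')=-\val_v(x)$. This is the local computation behind Lemma \ref{lemma: LA}.

Lemma \ref{lemma: WP} reaches the same conclusion from the identity
\[ \frac{dx\wedge dy}{xy}=\frac{dx\wedge dx'}{y}.\]
The theta functions are $y^bx^k$ and $y^b(x')^k$, for $b\in\Z$ and $k\in\N$.

\subsection{The Markov quiver}

For an integer $a\geq2$, let
\[ B_a=\begin{bmatrix}0&a&-a\\-a&0&a\\a&-a&0\end{bmatrix}.\]
Every exchange binomial in the initial seed is homogeneous for the grading in which each $x_i$ has degree $1$ and each $y_j$ has degree $0$. Let $\val_v$ be the corresponding monomial valuation.

When $a=2$, every seed has exchange matrix $\pm B_2$, and every mutable cluster variable is homogeneous of degree $1$. So $\val_v\geq0$ on $\A_\prin$, and $B_2$ does not have enough global monomials. By Lemma \ref{lemma: WP}, the form $\omega$ is not regular on $\A_\prin$, in agreement with the coefficient-free computation in \cite{Mul12}.

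Nevertheless, all theta functions are Laurent polynomials in this case; see \cite{Zho20} and \cite{MQ23}. So the algebra $\M$ in Theorem \ref{thm: Criterion} cannot be replaced by $\A_\prin$.

\subsection{Larger cyclic quivers}

Now let $a\geq3$. The algebra $\U_\prin$ is graded as above, and we claim that it has no non-zero element of negative degree.

Let $f\in\U_\prin$ be non-zero and homogeneous of degree $d$. Write
\[ f=g/x_1^{k_1}x_2^{k_2}x_3^{k_3},\]
with $g\in S$ and each $k_i\geq0$ as small as possible, and set $k=k_1+k_2+k_3$. Then $g$ has degree $d+k$. If $k_i>0$, the polynomial $g|_{x_i=0}$ is non-zero. It is divisible by the $k_i$th power of the $i$th exchange binomial, because $f$ remains Laurent after mutation at $i$. So $ak_i\leq d+k$, and this inequality also holds when $k_i=0$. Summing over $i$ gives
\[ 3d\geq(a-3)k\geq0.\]

Thus $\val_v\geq0$ on $\M$, and $\vartheta_q$ is an infinite series whenever $v(q)<0$. Failures of the conjecture of this kind were found in \cite{GHK15}. Theorem \ref{thm: Criterion} shows that, for every exchange matrix, the existence of an infinite theta function is detected by a valuation in the same way.

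\end{document}
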